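\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cc}{\mathsf{c}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\tr}{tr}

\title[Long-range order on fractal graphs]{Long-range order and exponential intersection tails on fractal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

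\begin{document}

\begin{abstract}
We prove that the classical XY model on a graph with uniform polynomial growth and sub-Gaussian heat kernel bounds has long-range order at low temperature if and only if the spectral dimension exceeds two. This is a converse of the Mermin--Wagner theorem for a class of graphs that contains the Menger sponge and all generalized Sierpi\'nski carpets. Below dimension two we determine the growth exponent of the correlation length. Both results follow from a construction of random paths with exponential intersection tails that needs neither coordinates nor symmetries. It is a randomized form of the replacement flow of Anttila and Eriksson-Bique.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
This paper concerns the question of which graphs allow a continuous symmetry to be spontaneously broken. On $\Z^d$ the answer is classical. There is no symmetry breaking for $d\le 2$ by the Mermin--Wagner theorem, and there is for $d\ge3$ by the theorem of Fr\"ohlich--Simon--Spencer \cite{FSS}.

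On a fractal, the role of $d$ is expected to be played by the \emph{spectral dimension} $d_s$, which is defined by the decay $n^{-d_s/2}$ of the return probability of the random walk. One half of this prediction is known: Cassi \cite{Cassi} and Merkl--Wagner \cite{MW} extended the Mermin--Wagner theorem to recurrent graphs. The other half, the \emph{inverse Mermin--Wagner theorem}, asserts that there is order at low temperature when $d_s>2$. It was put forward, for an averaged notion of transience, by Burioni--Cassi--Vezzani \cite{BCV}. Their argument rests on integrals with complex weights and, as far as we know, it has not been turned into a mathematical proof.

The rigorous methods that work on $\Z^3$ make strong use of the lattice. They are based on reflection positivity \cite{FSS}, on duality and expansions in vortices \cite{FS,KK}, or on the renormalization group \cite{Balaban}. The most flexible one is due to Garban--Spencer \cite{GS} and builds on the work of Abbe--Massouli\'e--Montanari--Sly--Srivastava \cite{AMMSS}; see Dario--Garban \cite{DG} for its use in random Euclidean environments. It reduces long-range order of the XY model to the existence of random paths with \emph{exponential intersection tails}. Such paths were found in $\Z^3$ by Benjamini--Pemantle--Peres \cite{BPP}, and their method was sharpened and applied to wedges in $\Z^3$ by H\"aggstr\"om--Mossel \cite{HM}. These constructions prescribe the coordinates of the path, and they have no evident counterpart in a graph with holes at every scale.

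Our goal is to construct such paths on all regular fractal graphs with $d_s>2$, and thereby to prove the inverse Mermin--Wagner theorem for the XY model on these graphs. The tool is the \emph{replacement flow}, which Anttila and Eriksson-Bique \cite{AEB} developed to prove moduli estimates on self-similar spaces.

\subsection{Basic framework}
Let $G=(V,E)$ be an infinite connected graph of bounded degree, with path metric $d$ and closed balls $B(x,r)$. For $U\subseteq V$, let $E(U)$ be the set of edges with both endpoints in $U$, and write
\[
\cE_U(f):=\sum_{\{u,v\}\in E(U)}|f(u)-f(v)|^2,\qquad \cE:=\cE_V .
\]

\begin{definition}\label{def:regular}
Let $d_f,d_w>0$. We call $G$ \emph{$(d_f,d_w)$-regular} if there are $C,\kappa\ge1$ such that the following hold for all $x\in V$ and $r\ge1$.
\begin{enumerate}
\item[(V)] $C^{-1}r^{d_f}\le |B(x,r)|\le Cr^{d_f}$.
\item[(P)] $\sum_{y\in B(x,r)}|f(y)-f_{B(x,r)}|^2\le Cr^{d_w}\cE_{B(x,\kappa r)}(f)$ for all $f:V\to\R$, where $f_B$ is the mean of $f$ over $B$.
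\item[(C)] Some function $\varphi$ equals $1$ on $B(x,r)$, vanishes outside $B(x,2r)$ and satisfies $\cE(\varphi)\le Cr^{d_f-d_w}$.
\end{enumerate}
The \emph{spectral dimension} is $d_s:=2d_f/d_w$.
\end{definition}

Conditions (P) and (C) hold whenever (V) holds and the random walk satisfies two-sided sub-Gaussian heat kernel bounds with walk dimension $d_w$; see \cite{BB04,GT}. We use nothing about the random walk beyond this.

\begin{example}[\textbf{Generalized Sierpi\'nski carpets}]
The graph of any generalized Sierpi\'nski carpet, in any dimension, satisfies such heat kernel bounds by Barlow--Bass \cite{BB99}. See also Murugan \cite{Mur} for a recent treatment of Poincar\'e inequalities on these carpets. Both $d_s<2$ and $d_s>2$ occur, and the value of $d_s$ is not known in closed form.
\end{example}

\begin{example}[\textbf{Menger sponge}]\label{ex:Menger}
Let $V$ consist of the points of $\Z_{\ge0}^3$ such that, in each ternary position, at most one of the three coordinates has the digit $1$. Join nearest neighbors. This is a generalized carpet, and it has $d_s>2$. Indeed, put $r=2\cdot3^n$, and let $a,b<3^n$ have no ternary digit $1$. The $4^n$ half-lines $\{(s,a,b):s\ge0\}$ are disjoint, lie in $V$, start in $B(0,r)$ and leave $B(0,2r)$ within $2r+1$ steps. So the function in (C) has energy at least $4^n/(2r+1)$, which gives $d_f-d_w\ge\log(4/3)/\log3$.
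\end{example}

\begin{example}[\textbf{Prescribed dimension}]
Barlow \cite{Barlow} constructed $(d_f,d_w)$-regular graphs for all $2\le d_w\le d_f+1$. In particular, every value $d_s>2$ occurs.
\end{example}

\subsection{Main results}
The \emph{XY model} on a finite set $\Lambda\subset V$ at inverse temperature $\beta>0$ is the probability measure on $(\R/2\pi\Z)^\Lambda$ with density proportional to
\[
\exp\Big(\beta\sum_{\{u,v\}\in E(\Lambda)}\cos(\theta_u-\theta_v)\Big).
\]
We denote its expectation by $\langle\cdot\rangle_\Lambda$. By Ginibre's inequality \cite{Ginibre}, the limit
\[
\tau_\beta(x,y):=\lim_{\Lambda\uparrow V}\langle\cos(\theta_x-\theta_y)\rangle_\Lambda
\]
exists and is increasing. The model has \emph{long-range order} if $\inf_{x,y}\tau_\beta(x,y)>0$.

\begin{theorem}\label{intro:LRO}
Let $G$ be a $(d_f,d_w)$-regular graph. The XY model on $G$ has long-range order for some $\beta$ if and only if $d_s>2$. More precisely:
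\begin{enumerate}
\item If $d_s>2$, there is $C\ge1$ such that for all $\beta\ge1$ and all distinct $x,y\in V$,
\[
\frac1{C\beta}\le 1-\tau_\beta(x,y)\le\frac C\beta .
\]
\item If $d_s\le2$, then for every $\beta$ we have $\tau_\beta(x,y)\to0$ as $d(x,y)\to\infty$.
\end{enumerate}
\end{theorem}

The new assertion is the upper bound in (1). The other two follow from the method of McBryan--Spencer \cite{McS}, and we include them to show that this bound is sharp. We are not aware of an earlier proof of long-range order even for the Menger sponge. The general result is Theorem \ref{thm:XY}, in which neither the volume nor the capacity of balls has to follow a power law.

Our second result shows that the method also finds the correct exponent in the recurrent case. Define the \emph{correlation length}
\[
\xi(\beta):=\sup\{r\ge0:\ \tau_\beta(x,y)\ge1/2\text{ whenever }d(x,y)\le r\}.
\]

\begin{theorem}\label{intro:length}
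Let $G$ be a $(d_f,d_w)$-regular graph with $d_s\le2$. Then
\[
\lim_{\beta\to\infty}\frac{\log\xi(\beta)}{\log\beta}=\frac1{d_w-d_f},
\]
where the right side is $\infty$ if $d_s=2$.
\end{theorem}

The geometric statement behind Theorem \ref{intro:LRO} is the following. We write $|\gamma\cap\gamma'|$ for the number of common vertices of two paths.

\begin{theorem}\label{intro:EIT}
Let $G$ be a $(d_f,d_w)$-regular graph with $d_s>2$. There is $S<\infty$ such that any two distinct vertices are joined by a random simple path $\gamma$ satisfying
\[
\E\exp\big(|\gamma\cap\gamma'|/S\big)\le e ,
\]
where $\gamma'$ is an independent copy of $\gamma$. Every vertex is also the starting point of a random infinite simple path satisfying this bound.
\end{theorem}

Applications to percolation and to non-abelian spins in a random environment are given in Section \ref{sec:further}. We do not treat the $O(N)$ model without disorder for $N\ge3$.

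\subsection{Main techniques}
A random path determines a unit flow, whose energy is at most the expected number of edges shared by two independent copies. Resistance estimates thus correspond to the first moment of $|\gamma\cap\gamma'|$, whereas we need an exponential moment.

The replacement flow of \cite[Section 5]{AEB}, which develops ideas of Barlow--Bass \cite{BB90} and Kwapisz \cite{Kwapisz}, lifts a flow from a coarse graph to a finer one. Each passage through a coarse cell is replaced by a member of a \emph{flow basis}, a family of fine flows that match where they meet. The energy of the lifted flow is at most a constant times the product of the coarse energy and the energy of the basis. The constant does not depend on the ratio of the two scales.

We perform this replacement on random paths, with three changes. First, consecutive basis paths are joined at a \emph{port}, which is a random point of a coarse cell, and the ports of different cells are independent. Random intermediate destinations are a standard device in routing \cite{VB}. Here they ensure that two paths which meet in one cell have forgotten this two cells later. A basis of parallel straight lines would have small energy, but it would keep the two paths together. Second, we erase loops after every replacement, so that one step of $\gamma$ is close to only boundedly many steps of $\gamma'$. Third, the basis is obtained from the Poincar\'e inequality and the capacity bound, in place of the reflections used in \cite{AEB}.

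The product bound for energies then becomes a bound for Laplace transforms (Proposition \ref{prop:replacement}). We lose a fixed constant in each replacement, and we gain the factor $L^{d_f-d_w}$, where $L$ is the ratio of consecutive scales. For large $L$ the gain dominates exactly when $d_s>2$.

\subsection*{Organization}
Section \ref{sec:prelim} states the general assumptions and introduces the graph approximations. Section \ref{sec:basis} constructs the flow bases. Section \ref{sec:replacement} contains the replacement argument and the proof of Theorem \ref{intro:EIT}. Theorems \ref{intro:LRO} and \ref{intro:length} are proved in Section \ref{sec:LRO}, and Section \ref{sec:further} collects further consequences.

\section{Preliminaries}\label{sec:prelim}

\subsection{Terminology of graphs}
A \emph{path} is a sequence of vertices in which consecutive ones are adjacent, and it is \emph{simple} if no vertex is repeated. A single vertex is a path. The number of edges of $\gamma$ is $\len(\gamma)$, and we often identify a path with its set of vertices or of edges. For $e=\{u,v\}$ we put $|df(e)|:=|f(u)-f(v)|$. The \emph{resistance} between distinct vertices is
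\[
\Res(x,y):=\sup\big\{|f(x)-f(y)|^2/\cE(f):\ 0<\cE(f)<\infty\big\}.
\]
The \emph{load} of a random simple path $\alpha$ is the function $\ell(e):=\PP(e\in\alpha)$ on the edges, and its \emph{energy} is $\|\ell\|_2^2=\sum_e\ell(e)^2$.

\subsection{Assumptions}
The proofs are carried out under the following hypothesis. A $(d_f,d_w)$-regular graph satisfies it with the counting measure and $\Psi(x,r)=r^{d_w}$.

\begin{assumption}\label{ass:main}
The graph $G$ is infinite and connected. There are a measure $\mu$ on $V$ with $0<\mu(x)<\infty$ for all $x$, a function $\Psi:V\times[1,\infty)\to(0,\infty)$, and constants $C_0,\kappa\ge1$ and $b_2\ge b_1>0$ with the following properties. We write
\[
\cc(x,r):=\mu(B(x,r))/\Psi(x,r).
\]
\begin{enumerate}[label=\textup{(A\arabic*)},leftmargin=*]
\item\label{A1} $\mu(B(x,2r))\le C_0\,\mu(B(x,r))$ for all $x\in V$ and $r>0$.
\item\label{A2} If $1\le r\le R$ and $d(x,y)\le R$, then
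\[
C_0^{-1}(R/r)^{b_1}\le \Psi(x,R)/\Psi(y,r)\le C_0(R/r)^{b_2}.
\]
\item\label{A3} For all $x\in V$, $r\ge1$ and $f:V\to\R$, with means taken with respect to $\mu$,
\[
\sum_{y\in B(x,r)}|f(y)-f_{B(x,r)}|^2\mu(y)\le C_0\Psi(x,r)\,\cE_{B(x,\kappa r)}(f).
\]
\item\label{A4} For all $x\in V$ and $r\ge1$ there is a function $\varphi_{x,r}$ which equals $1$ on $B(x,r)$, vanishes outside $B(x,2r)$ and satisfies $\cE(\varphi_{x,r})\le C_0\,\cc(x,r)$.
\end{enumerate}
\end{assumption}

The next hypothesis is the general form of $d_s>2$. It is in force only where we say so.

\begin{assumption}\label{ass:transient}
There are $c,\delta>0$ such that $\cc(x,r)\ge c\,r^\delta$ for all $x\in V$ and $r\ge1$.
\end{assumption}

The letter $C$ denotes constants that depend only on the data in Assumption \ref{ass:main}, unless other dependence is indicated. We write $a\asymp b$ if $C^{-1}b\le a\le Cb$.

We record some consequences of Assumption \ref{ass:main}. By \ref{A1}, adjacent vertices have comparable measure and the degrees are bounded. By \ref{A1} and \ref{A2}, if $r,s\ge1$, $r\asymp s$ and $d(x,y)\le Cr$, then
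\begin{equation}\label{eq:compare}
\mu(B(x,r))\asymp\mu(B(y,s)),\qquad\Psi(x,r)\asymp\Psi(y,s),\qquad \cc(x,r)\asymp\cc(y,s).
\end{equation}
By \ref{A1} and a comparison of volumes, there is $D>0$ such that for $R\ge r>0$,
\begin{equation}\label{eq:count}
\text{an $r$-separated set has at most $C(R/r)^D$ points in any ball of radius $R$.}
\end{equation}
Finally,
\begin{equation}\label{eq:bottom}
\cc(x,1)\le C\qquad\text{and}\qquad\cc(x,r)\ge(Cr)^{-1}.
\end{equation}
For the first bound, apply \ref{A3} with $r=1$ to the indicator function of $x$. For the second, note that $\varphi_{x,r}$ drops from $1$ to $0$ along a path with at most $2r+1$ edges.

\subsection{Graph approximations}
Let $L\ge2$ be an integer, to be chosen later, and put $r_k:=L^k$. \emph{Constants denoted by $C$ do not depend on $L$} until it is fixed in the proof of Theorem \ref{thm:paths}.

Let $V_k$ be a maximal subset of $V$ whose points are at mutual distance at least $r_k$, so that $V_0=V$. Let $\pi_k:V\to V_k$ send each vertex to a nearest point of $V_k$. Then $d(x,\pi_k(x))<r_k$. We set $G_0:=G$, and for $k\ge1$ we let $G_k$ be the graph on $V_k$ in which distinct $u,v$ are adjacent if $d(u,v)\le3r_k$. The map $\pi_k$ sends adjacent vertices of $G$ to equal or adjacent vertices of $G_k$. We abbreviate $\cc_k(u):=\cc(u,r_k)$.

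\section{Flow bases}\label{sec:basis}

This section provides the paths that will replace the edges of $G_{k+1}$. For $w\in V_{k+1}$, let $\nu_w$ be the restriction of $\mu$ to $B(w,r_{k+1})$, normalized to be a probability measure. It will be the law of the port at $w$.

\begin{theorem}\label{thm:basis}
Let $k\ge0$, and let $w,w'$ be adjacent in $G_{k+1}$. For all $z\in B(w,r_{k+1})$ and $z'\in B(w',r_{k+1})$ there is a probability measure $P^{w,w'}_{z,z'}$ on the simple paths of $G$ from $z$ to $z'$ inside $B(w,20\kappa r_{k+1})$, such that the following holds. Sample $(z,z')$ from $\nu_w\otimes\nu_{w'}$ and then $\alpha$ from $P^{w,w'}_{z,z'}$. Then
\begin{equation}\label{eq:basis}
\sum_{u\in V_k}\frac{\PP(u\in\pi_k(\alpha))^2}{\cc_k(u)}\le\frac{C}{\cc_{k+1}(w)}.
\end{equation}
\end{theorem}

We call this family of measures the \emph{flow basis} at level $k$. The law $\nu_w$ does not depend on the neighbor $w'$, which corresponds to the matching conditions in the flow bases of \cite{AEB}.

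Throughout the section we write $r:=r_{k+1}$, $B:=B(w,4r)$ and $U:=B(w,20\kappa r)$. For $\rho:E(U)\to[0,\infty)$, let $d_\rho(z,z')$ be the least value of $\sum_{e\in\alpha}\rho(e)$ over paths $\alpha$ from $z$ to $z'$ inside $U$. The first lemma uses the standard telescoping argument; see e.g.\ \cite{HK}.

\begin{lemma}\label{lem:distance}
For every $\rho:E(U)\to[0,\infty)$,
\[
\sum_{z,z'}\nu_w(z)\nu_{w'}(z')\,d_\rho(z,z')\le C\,\cc(w,r)^{-1/2}\,\|\rho\|_2 .
\]
\end{lemma}

\begin{proof}
Let $J$ be the integer with $8r\le2^J<16r$. For $z\in B$ and $0\le j\le J$, the ball $B(z,\kappa2^j)$ lies in $U$. Put
\[
g_j(z):=\Big(\frac1{\cc(z,2^j)}\sum_{e\in E(B(z,\kappa2^j))}\rho(e)^2\Big)^{1/2},\qquad g:=\sum_{j=0}^Jg_j .
\]
Suppose that $|df|\le\rho$ on $E(U)$. By \ref{A1} and \ref{A3}, the means of $f$ over $B(z,2^{j-1})$ and $B(z,2^j)$ differ by at most $Cg_j(z)$. Here $B(z,1/2)=\{z\}$. Since $B\subseteq B(z,2^J)$ and these balls have comparable measure, the means over them differ by at most $Cg_J(z)$. Hence $|f(z)-f_B|\le Cg(z)$ for all $z\in B$. Taking $f=d_\rho(z',\cdot)$ on $U$, we obtain
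\begin{equation}\label{eq:pointwise}
d_\rho(z,z')\le C\big(g(z)+g(z')\big)\qquad\text{for all }z,z'\in B.
\end{equation}

It remains to average $g$. By \ref{A2}, $\Psi(z,2^j)\le C2^{(j-J)b_1}\Psi(w,r)$ for $z\in B$. By \ref{A1}, every edge $e$ satisfies
\[
\sum_{z:\ e\in E(B(z,\kappa2^j))}\frac{\mu(z)}{\mu(B(z,2^j))}\le C .
\]
Exchanging the order of summation, we therefore get
\[
\frac1{\mu(B)}\sum_{z\in B}g_j(z)^2\mu(z)\le C\,2^{(j-J)b_1}\frac{\Psi(w,r)}{\mu(B)}\|\rho\|_2^2\le C\,2^{(j-J)b_1}\frac{\|\rho\|_2^2}{\cc(w,r)}.
\]
We take square roots and sum over $j$. This bounds the mean of $g$ over $B$ by $C\cc(w,r)^{-1/2}\|\rho\|_2$. Both $\nu_w$ and $\nu_{w'}$ are supported in $B$ and are at most $C\mu/\mu(B)$, so the claim follows from \eqref{eq:pointwise}.
\end{proof}

The next lemma is an instance of the duality between modulus and random paths; compare \cite{APC}.

\begin{lemma}\label{lem:energy}
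The measures $P^{w,w'}_{z,z'}$ can be chosen so that the load $\ell$ of the path $\alpha$ in Theorem \ref{thm:basis} satisfies $\|\ell\|_2^2\le C/\cc(w,r)$.
\end{lemma}

\begin{proof}
As the measures range over all possible choices, the loads form a non-empty compact convex subset of $\R^{E(U)}$. Let $\ell$ be its element of least norm. Then $\|\ell\|_2^2\le\sum_e\ell(e)\ell'(e)$ for every load $\ell'$ in this set. Let $\ell'$ be the load obtained by joining each pair $z,z'$ by a simple path that realizes $d_\ell(z,z')$. By Lemma \ref{lem:distance},
\[
\|\ell\|_2^2\le\sum_{z,z'}\nu_w(z)\nu_{w'}(z')\,d_\ell(z,z')\le C\,\cc(w,r)^{-1/2}\|\ell\|_2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basis}]
Take the measures from Lemma \ref{lem:energy}. Fix $u\in V_k$, and let $\varphi=\varphi_{u,r_k}$ be as in \ref{A4}. If $u\in\pi_k(\alpha)$, then $\alpha$ has a vertex at which $\varphi=1$. So either $\alpha$ starts in $B(u,2r_k)$, or $\sum_{e\in\alpha}|d\varphi(e)|\ge1$. Consequently
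\[
\PP(u\in\pi_k(\alpha))\le\nu_w(B(u,2r_k))+\sum_e\ell(e)|d\varphi(e)|.
\]
The function $|d\varphi|$ is supported on $E(B(u,3r_k))$. The Cauchy--Schwarz inequality and \ref{A4} give
\[
\frac{\PP(u\in\pi_k(\alpha))^2}{\cc_k(u)}\le\frac{2\,\nu_w(B(u,2r_k))^2}{\cc_k(u)}+C\sum_{e\in E(B(u,3r_k))}\ell(e)^2 .
\]
We sum this over $u\in V_k$. The balls $B(u,3r_k)$ have bounded overlap by \eqref{eq:count}, so the last terms add up to at most $C\|\ell\|_2^2\le C/\cc_{k+1}(w)$.

The first term on the right vanishes unless $d(u,w)\le r+2r_k\le2r$. In that case \ref{A1} and \ref{A2} give
\[
\frac{\nu_w(B(u,2r_k))}{\cc_k(u)}\le\frac{C\,\Psi(u,r_k)}{\mu(B(w,r))}\le\frac C{\cc_{k+1}(w)}.
\]
Since $\sum_u\nu_w(B(u,2r_k))\le C$ by bounded overlap, we obtain \eqref{eq:basis}.
\end{proof}

\section{Replacement of random paths}\label{sec:replacement}

For $\delta>0$ and $r\ge1$, define
\[
H_\delta(r):=\sup\big\{s^\delta/\cc(u,s):\ u\in V,\ 1\le s\le r\big\}.
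\]
This is finite by \eqref{eq:bottom}. Assumption \ref{ass:transient} says that $H_\delta$ is bounded for some $\delta>0$. The goal of the section is the following theorem.

\begin{theorem}\label{thm:paths}
Let $G$ satisfy Assumption \ref{ass:main}, and let $\delta>0$. There is a constant $C_\delta$ with the following property. For all distinct $x,y\in V$ there is a random simple path $\gamma$ from $x$ to $y$, taking finitely many values, such that
\begin{equation}\label{eq:laplace}
\E\,e^{t|\gamma\cap\gamma'|}\le e^{tS}\quad\text{for }0\le t\le1/S,\qquad\text{where }S:=C_\delta H_\delta(d(x,y)).
\end{equation}
Here $\gamma'$ is an independent copy of $\gamma$.
\end{theorem}

\subsection{Replacement rule}
Fix $x$ and $y$. A \emph{path of level $k$} is a simple path in $G_k$ from $\pi_k(x)$ to $\pi_k(y)$. Given a path $\gamma=[w_0,\dots,w_n]$ of level $k+1$, where $n\ge0$, we define its \emph{replacement} $\widetilde\gamma$, a random path of level $k$, as follows.
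\begin{enumerate}
\item Sample independent ports $z_0,\dots,z_n$, where $z_j$ has law $\nu_{w_j}$.
\item Given the ports, sample independent paths $\alpha_1,\dots,\alpha_n$, where $\alpha_j$ has law $P^{w_{j-1},w_j}_{z_{j-1},z_j}$. Let $\alpha_0$ be a geodesic from $x$ to $z_0$, and let $\alpha_{n+1}$ be a geodesic from $z_n$ to $y$, both chosen by a fixed rule.
\item Concatenate $\alpha_0,\dots,\alpha_{n+1}$, apply $\pi_k$, and erase repetitions and loops in chronological order.
\end{enumerate}
The \emph{pieces} of the replacement are the sets $Q_j:=\pi_k(\alpha_j)\subseteq V_k$. Thus
\begin{equation}\label{eq:pieces}
\widetilde\gamma\subseteq Q_0\cup\dots\cup Q_{n+1}.
\end{equation}
Put $K:=96\kappa$. Since $d(w_{j-1},w_j)\le3r_{k+1}$ and $\pi_k$ moves points by less than $r_k$, we have
\begin{equation}\label{eq:local}
Q_j\subseteq B\big(w_j,\tfrac K4r_{k+1}\big)\quad\text{for }0\le j\le n,\qquad Q_{n+1}\subseteq B\big(w_n,\tfrac K4r_{k+1}\big).
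\end{equation}

\subsection{Overlaps}
For finite sets $Q,Q'\subseteq V_k$ we define the \emph{overlap}
\[
I_k(Q,Q'):=\sum_{\substack{u\in Q,\ u'\in Q'\\ d(u,u')\le Kr_k}}\frac1{\cc_k(u)} .
\]
It is monotone and subadditive in each argument. It takes the place that the energy of a flow has in \cite{AEB}.

By \eqref{eq:count}, there is an integer $N_0$, independent of $k$ and $L$, such that every ball of radius $Kr_k$ contains at most $N_0$ points of $V_k$. Also, a ball of radius $Kr_{k+1}$ contains at most $CL^D$ points of $V_k$. Hence, for a suitable $C_1$ independent of $L$,
\begin{equation}\label{eq:M}
I_k(Q,Q')\le M_k:=C_1L^D\sup_{u\in V}\frac1{\cc(u,r_k)}
\end{equation}
whenever at least one of $Q,Q'$ lies in a ball of radius $Kr_{k+1}$.

The next proposition is the main step of the paper.

\begin{proposition}\label{prop:replacement}
There are constants $C_*\ge1$ and $\chi\ge4$, independent of $k$, $L$, $x$ and $y$, with the following property. Let $\gamma,\gamma'$ be fixed paths of level $k+1$, and let $\widetilde\gamma,\widetilde\gamma'$ be independent replacements of them. Then, for $0\le t\le1/(\chi M_k)$,
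\[
\E\exp\big(tI_k(\widetilde\gamma,\widetilde\gamma')\big)\le\exp\big(4tM_k+C_*t\,I_{k+1}(\gamma,\gamma')\big).
\]
\end{proposition}

\begin{proof}
We mark with a prime all objects that belong to $\gamma'$. Define
\[
\mathcal P:=\big\{(i,j):\ 1\le i\le n,\ 1\le j\le n',\ d(w_i,w'_j)\le Kr_{k+1}\big\},\qquad X_{ij}:=I_k(Q_i,Q'_j).
\]
If $1\le i\le n$, $1\le j\le n'$ and $X_{ij}>0$, then \eqref{eq:local} gives
\[
d(w_i,w_j')\le\tfrac K2r_{k+1}+Kr_k\le Kr_{k+1},
\]
so $(i,j)\in\mathcal P$. By \eqref{eq:M}, each of the four end pieces $Q_0,Q_{n+1},Q_0',Q'_{n'+1}$ has overlap at most $M_k$ with any set. It follows from \eqref{eq:pieces} that
\begin{equation}\label{eq:split}
I_k(\widetilde\gamma,\widetilde\gamma')\le4M_k+\sum_{(i,j)\in\mathcal P}X_{ij},\qquad\text{and}\qquad 0\le X_{ij}\le M_k .
\end{equation}

We first estimate the means. Let $(i,j)\in\mathcal P$, and put $b(u):=\PP(u\in Q_i)$ and $b'(u):=\PP(u\in Q_j')$. The sets $Q_i$ and $Q_j'$ are independent. Using $2bb'\le b^2+b'^2$, the definition of $N_0$ and \eqref{eq:compare}, we get
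\[
\E X_{ij}=\sum_{\substack{u,u'\in V_k\\ d(u,u')\le Kr_k}}\frac{b(u)b'(u')}{\cc_k(u)}\le C\sum_{u\in V_k}\frac{b(u)^2+b'(u)^2}{\cc_k(u)}.
\]
The path $\alpha_i$ is distributed as in Theorem \ref{thm:basis} for the pair $w_{i-1},w_i$, and likewise for $\alpha_j'$. Both $w_{i-1}$ and $w'_{j-1}$ are within distance $(K+3)r_{k+1}$ of $w_i$. So \eqref{eq:basis} and \eqref{eq:compare} give $\E X_{ij}\le C/\cc_{k+1}(w_i)$. Since $\gamma$ and $\gamma'$ are simple, distinct elements of $\mathcal P$ correspond to distinct pairs of vertices. Therefore
\begin{equation}\label{eq:mean}
\sum_{(i,j)\in\mathcal P}\E X_{ij}\le C_2\,I_{k+1}(\gamma,\gamma').
\end{equation}

Next we use the independence of the ports. We may realize $\alpha_i$ as a function of $z_{i-1}$, $z_i$ and an auxiliary variable $\omega_i$, where all ports and auxiliary variables, primed or not, are independent. Say that two distinct pairs $(i_1,j_1),(i_2,j_2)\in\mathcal P$ \emph{conflict} if $|i_1-i_2|\le1$ or $|j_1-j_2|\le1$. In a family of pairs without conflicts, the variables $X_{ij}$ are functions of disjoint sets of these variables, and so they are independent.

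Because $\gamma'$ is simple, each index $i$ occurs in at most $N_0$ elements of $\mathcal P$. Because $\gamma$ is simple, the same holds for each index $j$. Thus a pair conflicts with fewer than $\chi:=6N_0$ others. A greedy coloring splits $\mathcal P$ into $\chi$ families $\mathcal P_1,\dots,\mathcal P_\chi$ without conflicts. As in \cite{Janson}, H\"older's inequality now gives
\[
\E\exp\Big(t\sum_{\mathcal P}X_{ij}\Big)\le\prod_{a=1}^\chi\Big(\E\exp\Big(\chi t\sum_{\mathcal P_a}X_{ij}\Big)\Big)^{1/\chi}=\prod_{\mathcal P}\big(\E e^{\chi tX_{ij}}\big)^{1/\chi}.
\]
We have $0\le\chi tX_{ij}\le1$, and $e^s\le1+2s$ for $s\in[0,1]$. Hence $\E e^{\chi tX_{ij}}\le\exp(2\chi t\,\E X_{ij})$. Together with \eqref{eq:split} and \eqref{eq:mean}, this proves the claim with $C_*:=\max\{2C_2,1\}$.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{thm:paths}]
Fix $L\ge2$ with $L^\delta\ge2C_*$. This is possible because $C_*$ does not depend on $L$. Let $m\ge1$ be the least integer with $r_m\ge d(x,y)$, so that $r_m\le L\,d(x,y)$. The vertices $\pi_m(x)$ and $\pi_m(y)$ are equal or adjacent in $G_m$, and thus form a path $\gamma_m$ of level $m$. For $k=m-1,\dots,0$, let $\gamma_k$ be a replacement of $\gamma_{k+1}$, sampled with fresh randomness. Then $\gamma:=\gamma_0$ is a simple path in $G$ from $x$ to $y$, and it takes finitely many values. Let $(\gamma_k')_k$ be an independent copy of this sequence.

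Put $S_0:=\sum_{k=0}^mC_*^kM_k$. Let $0\le s\le1/(\chi S_0)$ and $s_k:=C_*^ks$. Then $s_k\le1/(\chi M_k)$ for all $k\le m$. Applying Proposition \ref{prop:replacement} conditionally on $(\gamma_{k+1},\gamma'_{k+1})$, we get
\[
\E\exp\big(s_kI_k(\gamma_k,\gamma_k')\big)\le e^{4s_kM_k}\,\E\exp\big(s_{k+1}I_{k+1}(\gamma_{k+1},\gamma_{k+1}')\big)
\]
for $0\le k<m$. At the top level, $I_m(\gamma_m,\gamma_m')\le M_m$ by \eqref{eq:M}. Multiplying these bounds gives
\[
\E\exp\big(sI_0(\gamma,\gamma')\big)\le e^{4sS_0}.
\]
By \eqref{eq:bottom}, $|\gamma\cap\gamma'|\le C_3I_0(\gamma,\gamma')$ for a constant $C_3$. Since $\chi\ge4$, the inequality in \eqref{eq:laplace} holds for every $S\ge\chi C_3S_0$ and $0\le t\le1/S$.

Finally, our choice of $L$ gives $C_*^k\le2^{-k}r_k^\delta$. Hence
\[
S_0\le2C_1L^DH_\delta(r_m)\le2C_1L^DH_\delta\big(L\,d(x,y)\big).
\]
By \eqref{eq:compare}, $H_\delta(Lr)$ is at most $H_\delta(r)$ times a constant depending on $L$ and $\delta$. This completes the proof.
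\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:EIT}]
Here $\cc(u,s)\asymp s^{d_f-d_w}$, so $H_\delta$ is bounded for $\delta=d_f-d_w>0$. The first assertion follows from Theorem \ref{thm:paths}.

For the second, let $y$ tend to infinity. The finite and infinite simple paths from $x$ form a compact space under convergence of initial segments. So a subsequence of the laws converges weakly, and the limit is carried by infinite paths. The function $|\gamma\cap\gamma'|$ is lower semicontinuous, and therefore the bound passes to the limit.
\end{proof}

\section{Long-range order}\label{sec:LRO}

We now prove the following general result, and then deduce Theorems \ref{intro:LRO} and \ref{intro:length}.

\begin{theorem}\label{thm:XY}
Let $G$ satisfy Assumption \ref{ass:main}, and let $\delta>0$. There is a constant $C_\delta'$ such that for all $\beta\ge1$ and all distinct $x,y\in V$,
\[
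\tau_\beta(x,y)\ge1-\frac{C_\delta'H_\delta(d(x,y))}\beta .
\]
In particular, if Assumption \ref{ass:transient} also holds, then the XY model has long-range order for all large $\beta$.
\end{theorem}

\subsection{From paths to correlations}
The passage from Theorem \ref{thm:paths} to Theorem \ref{thm:XY} is due to \cite{AMMSS} and \cite{GS}. We give the short proofs, since we need them for general graphs and for paths that are not oriented.

Let $\Lambda\subset V$ be finite, and let $\mathsf G\subseteq U(N)$ be a compact group. Let $(g_u)_{u\in\Lambda}$ be independent and Haar distributed. Independently of these, let $Z_{uv}=Z_{vu}^{-1}\in\mathsf G$ be independent over the edges of $\Lambda$, with $\E Z_{uv}=\lambda\,\mathrm{Id}$ for some $0<\lambda\le1$. Put $Y_{uv}:=g_uZ_{uv}g_v^{-1}$. We write $\|\cdot\|$ for the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:estimator}
Let $\gamma$ be a random simple path from $x$ to $y$ in $\Lambda$, and let $\gamma'$ be an independent copy. Then $m_{xy}:=\E[g_xg_y^{-1}\mid Y]$ satisfies
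\[
\frac1N\,\E\|m_{xy}\|^2\ge\big(\E\,\lambda^{-2|\gamma\cap\gamma'|}\big)^{-1}.
\]
\end{lemma}

\begin{proof}
For a simple path $\alpha$ from $x$ to $y$, let $Y_\alpha$ and $Z_\alpha$ be the ordered products along $\alpha$. Then $Y_\alpha=g_xZ_\alpha g_y^{-1}$ and $\E Z_\alpha=\lambda^{\len(\alpha)}\mathrm{Id}$. Define
\[
T:=\sum_\alpha\PP(\gamma=\alpha)\,\lambda^{-\len(\alpha)}\,Y_\alpha .
\]
Since $T$ is a function of $Y$, we have $\E\tr(Tm_{xy}^*)=\E\tr(Tg_yg_x^{-1})=N$.

Suppose that $\alpha$ and $\alpha'$ have $n$ common edges. Every other edge of these paths contributes exactly one factor to $Z_\alpha Z_{\alpha'}^*$, and integrating that factor replaces it by $\lambda\,\mathrm{Id}$. The remaining product is unitary. Thus
\[
|\E\tr(Y_\alpha Y_{\alpha'}^*)|=|\E\tr(Z_\alpha Z_{\alpha'}^*)|\le N\lambda^{\len(\alpha)+\len(\alpha')-2n}.
\]
As $n\le|\alpha\cap\alpha'|$, we get $\E\|T\|^2\le N\,\E\lambda^{-2|\gamma\cap\gamma'|}$. The claim follows from the Cauchy--Schwarz inequality $N^2\le\E\|T\|^2\,\E\|m_{xy}\|^2$.
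\end{proof}

Given real numbers $\omega_{uv}=-\omega_{vu}$, let $\langle\cdot\rangle^\omega_\Lambda$ refer to the XY model in which $\cos(\theta_u-\theta_v)$ is replaced by $\cos(\theta_u-\theta_v-\omega_{uv})$. The next inequality is due to Messager--Miracle-Sol\'e--Pfister \cite{MMP}.

\begin{lemma}\label{lem:MMP}
For every $\omega$ we have $|\langle e^{i(\theta_x-\theta_y)}\rangle_\Lambda^\omega|\le\langle\cos(\theta_x-\theta_y)\rangle_\Lambda$.
\end{lemma}

\begin{proof}
Let $\psi\in\R$, and write
\[
\langle\cos(\theta_x-\theta_y)\rangle_\Lambda-\langle\cos(\theta'_x-\theta'_y-\psi)\rangle^\omega_\Lambda
\]
as a single integral over $(\theta,\theta')$. The substitution $\theta=\phi-\phi'$, $\theta'=\phi+\phi'$ preserves Haar measure. It turns the difference into a positive multiple of
\[
\iint F(\phi)F(\phi')\exp\Big(2\beta\sum_{e\in E(\Lambda)}F_e(\phi)F_e(\phi')\Big)\,d\phi\,d\phi',
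\]
where $F(\phi)=\sin(\phi_x-\phi_y-\psi/2)$ and $F_{\{u,v\}}(\phi)=\cos(\phi_u-\phi_v-\omega_{uv}/2)$. Expanding the exponential exhibits this integral as a sum of squares with non-negative coefficients. Since $\psi$ is arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:XY}]
Let $\gamma$ and $S$ be as in Theorem \ref{thm:paths}, and let $\Lambda$ contain all values of $\gamma$. We apply Lemma \ref{lem:estimator} with $\mathsf G=U(1)$, giving $Z_{uv}$ the density proportional to $e^{\beta\operatorname{Re}z}$. Its mean $\lambda=\lambda(\beta)$ lies in $(0,1)$ and equals $1-1/(2\beta)+O(\beta^{-2})$ as $\beta\to\infty$. So there is an absolute constant $a$ with $\log(1/\lambda)\le a/\beta$ for all $\beta\ge1$.

Write $g_u=e^{i\theta_u}$ and $Y_{uv}=e^{i\omega_{uv}}$. By Bayes' formula, the conditional law of $\theta$ given $Y$ is $\langle\cdot\rangle_\Lambda^\omega$. Lemma \ref{lem:MMP} and monotonicity in $\Lambda$ therefore give $|m_{xy}|\le\tau_\beta(x,y)$.

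If $2aS\le\beta$, we may take $t=2\log(1/\lambda)$ in \eqref{eq:laplace}. Then Lemma \ref{lem:estimator} gives $\tau_\beta(x,y)^2\ge\lambda^{2S}$, and so
\[
\tau_\beta(x,y)\ge\lambda^S\ge1-aS/\beta .
\]
If $2aS>\beta$, then $\tau_\beta(x,y)\ge0>1-2aS/\beta$. In both cases the claim holds with $C_\delta'=2aC_\delta$.
\end{proof}

\subsection{Upper bounds}
The following estimate is the argument of McBryan--Spencer \cite{McS}, written for a general graph.

\begin{lemma}\label{lem:McS}
For $\beta\ge1$ and $x\ne y$ we have $\tau_\beta(x,y)\le\exp\big(-\Res(x,y)/(4\beta)\big)$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a finite connected set containing $x$ and $y$, and let $a:\Lambda\to\R$. Shift each variable $\theta_u$ to $\theta_u+ia_u$. Since $\operatorname{Re}\cos(s+it)\le\cos s+\cosh t-1$, we obtain
\[
\langle\cos(\theta_x-\theta_y)\rangle_\Lambda\le\exp\Big(a_y-a_x+\beta\sum_{e\in E(\Lambda)}\big(\cosh|da(e)|-1\big)\Big).
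\]
Let $h$ be the potential of the unit current from $x$ to $y$ in $\Lambda$. Then $|dh|\le1$ and $h(x)-h(y)=\cE_\Lambda(h)\ge\Res(x,y)$. Take $a=h/(2\beta)$, use $\cosh t-1\le t^2$ for $|t|\le1$, and let $\Lambda\uparrow V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:LRO}]
Suppose that $d_s>2$. Then Assumption \ref{ass:transient} holds, and Theorem \ref{thm:XY} gives the upper bound in (1). The lower bound follows from Lemma \ref{lem:McS}, because $\Res(x,y)\ge1/\deg(x)$.

Suppose that $d_s\le2$, and let $d(x,y)\ge4^n$. The functions $\varphi_{x,4^j}$, $0\le j<n$, have bounded energy, and their gradients are supported on disjoint sets of edges. Their sum $f$ thus satisfies $f(x)=n$, $f(y)=0$ and $\cE(f)\le Cn$. Hence $\Res(x,y)\ge n/C$, and Lemma \ref{lem:McS} proves (2) for $\beta\ge1$. Smaller $\beta$ are covered because $\tau_\beta$ increases with $\beta$ by Ginibre's inequality.
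\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:length}]
Put $\zeta:=d_w-d_f\ge0$. For every $\delta>0$ we have $H_\delta(r)\le Cr^{\zeta+\delta}$. By Theorem \ref{thm:XY}, there is $c_\delta>0$ such that $\xi(\beta)\ge c_\delta\beta^{1/(\zeta+\delta)}$ for all large $\beta$. Letting $\delta\to0$ gives the lower bound for the limit, and settles the case $\zeta=0$.

If $\zeta>0$ and $d(x,y)\ge3$, then (C) with $r=d(x,y)/3$ shows that $\Res(x,y)\ge d(x,y)^\zeta/C$. Lemma \ref{lem:McS} now gives $\xi(\beta)\le C\beta^{1/\zeta}$ for $\beta\ge1$.
\end{proof}

\begin{remark}\label{rem:magnetization}
Long-range order implies spontaneous magnetization. Fix all spins outside a finite set $\Lambda\ni x$ to be $0$. This amounts to adding infinitely strong couplings between them. By Ginibre's inequality, the mean of $\cos\theta_x$ is then at least $\tau_\beta(x,y)$ for every $y\notin\Lambda$. So under Assumptions \ref{ass:main} and \ref{ass:transient}, letting $\Lambda\uparrow V$ yields, for large $\beta$, a Gibbs state that is not invariant under rotations.
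\end{remark}

\section{Some further results}\label{sec:further}

We end with two more consequences of Theorem \ref{thm:paths}. Suppose that $G$ satisfies Assumptions \ref{ass:main} and \ref{ass:transient}, and fix $S$ so that the inequality in \eqref{eq:laplace} holds for all $x\ne y$ and $0\le t\le 1/S$.

The first consequence is obtained by the second moment argument of \cite{BPP}.

\begin{proposition}
If $p\ge e^{-1/(2S)}$, then Bernoulli bond percolation on $G$ with parameter $p$ almost surely has a transient infinite cluster.
\end{proposition}

\begin{proof}
Let $\gamma$ be the random path from $x$ to $y$. Send flow along each open path $\alpha$, in the amount $\PP(\gamma=\alpha)p^{-\len(\alpha)}$. This gives a flow from $x$ to $y$ through open edges. Let $W$ be its strength and $F$ its energy. Then $\E W=1$, and with $n:=|\gamma\cap\gamma'|$,
\[
\E W^2\le\E p^{-n}\le e,\qquad \E F\le\E[np^{-n}]\le2S\,\E e^{n/S}\le2eS .
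\]
By the Paley--Zygmund and Markov inequalities, with probability at least $1/(8e)$ we have both $W\ge1/2$ and $F\le16e^2S$. Taking $y\notin B(x,r)$, we see that with this probability the resistance in the open subgraph between $x$ and $V\setminus B(x,r)$ is at most $64e^2S$. These events decrease with $r$, so the cluster of $x$ is transient with positive probability. The existence of a transient cluster is a tail event, and the claim follows.
\end{proof}

The second extends a theorem of Garban--Spencer \cite{GS} from $\Z^d$ to our graphs. Let $\mathsf G$ be $SO(N)$ with $N\ge3$, or $SU(N)$ with $N\ge2$. Give the variables $Z_{uv}$ of Section \ref{sec:LRO} the density proportional to $\exp(\beta\operatorname{Re}\tr Z)$. Let $\langle\cdot\rangle^Y_\Lambda$ refer to the measure on $\mathsf G^\Lambda$ with density proportional to
\[
\exp\Big(\beta\sum_{\{u,v\}\in E(\Lambda)}\operatorname{Re}\tr\big(g_u^{-1}Y_{uv}g_v\big)\Big).
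\]
This is the $\mathsf G$-valued spin model with quenched disorder on the Nishimori line.

\begin{proposition}
As $\beta\to\infty$,
\[
\inf_{x\ne y}\ \liminf_{\Lambda\uparrow V}\ \frac1N\,\E\big\|\langle g_xg_y^{-1}\rangle_\Lambda^Y\big\|^2\longrightarrow1 .
\]
\end{proposition}

\begin{proof}
The law of $Z_{uv}$ is invariant under conjugation and inversion, and it concentrates at the identity as $\beta\to\infty$. By Schur's lemma, $\E Z_{uv}=\lambda\,\mathrm{Id}$ with $\lambda$ real and $\lambda\to1$. By Bayes' formula, $\langle g_xg_y^{-1}\rangle^Y_\Lambda=m_{xy}$. Lemma \ref{lem:estimator} and \eqref{eq:laplace} show that the quantity in the statement lies in $[\lambda^{2S},1]$ for large $\beta$.
\end{proof}

Assumptions \ref{ass:main} and \ref{ass:transient} cover more than regular fractals. For example, they hold on every bounded degree graph with volume doubling, the Poincar\'e inequality (P) with $d_w=2$, and $|B(x,r)|\ge cr^{2+\delta}$. In that case \ref{A4} is satisfied by a function that is piecewise linear in $d(x,\cdot)$. We allowed general $\mu$ and $\Psi$ because conditions of this form arise in the characterization of the elliptic Harnack inequality by Barlow--Murugan \cite{BM}.

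Transience by itself does not imply long-range order, since on any tree $\tau_\beta(x,y)=\lambda(\beta)^{d(x,y)}$. Our argument does not decide whether Assumption \ref{ass:transient} can be relaxed to uniform transience, nor whether correlations decay polynomially at low temperature when $d_s=2$. In both cases the obstacle is the constant $C_*$ that is lost in each replacement.

\end{document}
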